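\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{corintro}{Corollary}
\newtheorem*{propintro}{Proposition}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\ia}{\mathrm{IA}_N(\mathbb{Z}/3\mathbb{Z})}
\newcommand{\calf}{\mathcal{F}}

\title{Commensurations of normal subgroups of $\Aut(F_N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bridson and Wade proved that for $N\ge 3$, both $\Aut(F_N)$ and its Torelli subgroup have abstract commensurator $\Aut(F_N)$. They left open the case of the deeper terms of the Andreadakis--Johnson filtration. We settle this for every term and every $N\ge 3$. More generally, we prove that $\Aut(F_N)\to\Comm(\Gamma)$ is an isomorphism whenever $\Gamma$ is a normal subgroup of $\Aut(F_N)$ that meets $\Aut(F_{N-1})$ nontrivially. This is an analogue of the theorem of Brendle and Margalit on normal subgroups of mapping class groups, in which the support of the given element may be as large as a corank one free factor.
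\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The \emph{abstract commensurator} $\Comm(\Gamma)$ of a group $\Gamma$ consists of the isomorphisms between its finite-index subgroups, two of them being identified when they coincide on a smaller finite-index subgroup. If $\Gamma$ is normal in $G$, conjugation defines a map $G\to\Comm(\Gamma)$. When this map is an isomorphism, the whole of $G$ can be recovered from any finite-index subgroup of $\Gamma$. One would like to know which normal subgroups have this property when $G$ is a mapping class group, $\Out(F_N)$ or $\Aut(F_N)$.

For extended mapping class groups of closed surfaces of genus at least $3$, Ivanov \cite{Iva} treated the whole group. Brendle and Margalit \cite{BM} then treated every normal subgroup containing a nontrivial element supported on roughly a third of the surface or less. Some bound on the support is needed: Clay, Mangahas and Margalit \cite{CMM} built normal subgroups that are generated by reducible elements and are right-angled Artin groups. For $\Out(F_N)$, the whole group was treated by Farb and Handel \cite{FH} when $N\ge 4$. Horbez and Wade \cite{HW} extended their theorem to $N=3$ and to a large class of subgroups, which for $N\ge 4$ includes all terms of the Andreadakis--Johnson filtration of $\Out(F_N)$.

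Less is known about $\Aut(F_N)$, and there is no known way of transferring these results to it. Dyer and Formanek \cite{DF} showed that all its automorphisms are inner. Bridson and Wade \cite{BW} computed, for $N\ge 3$, the commensurator of $\Aut(F_N)$, of its Torelli subgroup $\IA_N$, and of every subgroup containing a power of each Nielsen automorphism. Their proof follows the conjugations by powers of primitive elements. These are absent from the deeper terms
\[\IA_N(k)=\ker\big(\Aut(F_N)\to\Aut(F_N/\gamma_{k+1}F_N)\big),\qquad k\ge 2,\]
of the Andreadakis--Johnson filtration, whose commensurators are left as an open problem in \cite[Section~1.1]{BW}.

Our main result solves this problem. We view $\Aut(F_{N-1})$ inside $\Aut(F_N)$ as the group of automorphisms that fix the last basis element and preserve the subgroup generated by the others.

\begin{thmone}
Let $N\ge 3$, and let $\Gamma$ be a normal subgroup of $\Aut(F_N)$ such that $\Gamma\cap\Aut(F_{N-1})\neq 1$.
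\\ Then the natural map $\Aut(F_N)\to\Comm(\Gamma)$ is an isomorphism, and so is the natural map $\Aut(F_N)\to\Aut(\Gamma)$.
\end{thmone}

\begin{corintro}
For all $N\ge 3$ and $k\ge 1$, we have $\Comm(\IA_N(k))\cong\Aut(\IA_N(k))\cong\Aut(F_N)$.
\end{corintro}

We will in fact compare two such subgroups, possibly in different ranks.

\begin{thmtwo}
Let $N,M\ge 3$, and let $\Gamma\subseteq\Aut(F_N)$ and $\Gamma'\subseteq\Aut(F_M)$ be normal subgroups as in Theorem~1. Let $f$ be an isomorphism from a finite-index subgroup of $\Gamma$ to a finite-index subgroup of $\Gamma'$.
\\ Then $N=M$, and there is a unique isomorphism $\alpha\colon F_N\to F_M$ such that $f(\gamma)=\alpha\gamma\alpha^{-1}$ for all $\gamma$ in the domain of $f$.
\end{thmtwo}

In particular, two of these subgroups are isomorphic only if they are equal, and the groups $\IA_N(k)$ are pairwise not abstractly commensurable.

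\medskip
\noindent\emph{Example.} The hypothesis of Theorem~1 holds as soon as $\Aut(F_N)/\Gamma$ contains no copy of $\Aut(F_{N-1})$. This covers all amenable quotients and all torsion quotients. For $N\ge 4$ it covers the kernel of every finite-dimensional linear representation, by \cite{FP}. The hypothesis also holds for the kernel of $\Aut(F_N)\to\Aut(F_N/R)$ whenever $R$ is a characteristic subgroup that meets $F_{N-1}$ nontrivially. For instance, $F_N/R$ may be any free nilpotent, free solvable or free Burnside group.

\medskip
We add three comments. First, some hypothesis on $\Gamma$ is necessary. The group $\Inn(F_N)$ is free, and there are many other free normal subgroups by \cite{GeH,DGO}. Second, the theorem fails for $N=2$, already for $\Aut(F_2)$ itself \cite{BW}. Third, we recover the results of \cite{BW} that concern normal subgroups, but we say nothing about subgroups that are not normal.

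Our starting point is the key idea of \cite{HW}. The left and right twists of a free splitting form a direct product of two free groups, and such a product acts in a very restricted way on relative free factor graphs. Horbez and Wade credit Bridson with the suggestion of using these products, and they rely on work of Guirardel and Levitt on stabilizers of $\mathbb{R}$-trees. In $\Aut(F_N)$, products with the maximal number of factors were used in \cite{BW} to detect inner automorphisms. Our argument differs from these papers in two respects:
\begin{itemize}
\item We only use products of two factors, so the twisting elements are allowed to fill a corank one free factor.
\item We do not use the rigidity of any graph. Its role is played by the action of $F_N$ on $\Gamma$ by conjugation.
\end{itemize}

\paragraph*{Strategy of proof.} The subgroup $\Gamma$ contains commuting nonabelian groups of left and right twists for every decomposition $F_N=A\ast\langle z\rangle$. The main step is to show that $f$ sends inner automorphisms to inner automorphisms. For this we apply the following statement to the images under $f$ of the two groups of twists.

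\begin{propintro}
Let $R$ be a characteristic subgroup of $F_N$, and let $Q_1,Q_2$ be commuting nonabelian free subgroups of $\Aut(F_N)$ which act trivially on $F_N/R$.
\\ Then some nontrivial element of $R$ is fixed by a nonabelian subgroup of $Q_1$ or of $Q_2$.
\end{propintro}

This yields an inner automorphism in $\Gamma'$ whose preimage commutes with many twists. The preimage lies in a free normal subgroup of the domain of $f$, and this forces it to be inner. We then pass from these few inner automorphisms to all of them, using the Bestvina--Handel bound on fixed subgroups.

Once inner automorphisms are preserved, conjugation by an element of $F_M$ can be pulled back by $f$ to a commensuration of $\Gamma$ that does not change outer classes. Such a commensuration permutes the lifts of a group of twists. It therefore acts on the Bass--Serre tree of $A\ast\langle z\rangle$, and we show that it comes from an element of $F_N$. This produces the isomorphism between $F_M$ and $F_N$. The last step is in the spirit of Burnside's criterion for completeness, which was used in \cite{DF}.

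\paragraph*{Organization of the paper.} Section~\ref{sec:background} states the results that we quote, and Section~\ref{sec:twists} contains the computations with twists. The above proposition is proved in Section~\ref{sec:products}. We show that inner automorphisms are preserved in Section~\ref{sec:inner}, and we study commensurations that fix all outer classes in Section~\ref{sec:outer}. The theorems are deduced in Section~\ref{sec:conclusion}.

\section{Background}\label{sec:background}

\emph{In this section, we fix notation and record the facts about free groups and their automorphisms that will be used later.}

\subsection{Free groups}

Let $F$ be a nonabelian free group of finite rank. We write $\ad_g(x)=gxg^{-1}$ and $[a,b]=aba^{-1}b^{-1}$. For $\phi\in\Aut(F)$ we have $[\phi,\ad_g]=\ad_{\phi(g)g^{-1}}$, so $\phi$ commutes with $\ad_g$ exactly when it fixes $g$. For $Q\subseteq\Aut(F)$, we let $\Fix(Q)$ be the subgroup of elements fixed by all of $Q$.

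The following facts are standard, and will mostly be used without comment.
\begin{enumerate}[(F1)]
\item Roots are unique in $F$, centralizers of nontrivial elements are cyclic, and nonabelian subgroups have trivial centralizer. Hence two automorphisms in the same outer class that agree on a nonabelian subgroup are equal.
\item In a nonabelian free group of any rank, nontrivial normal subgroups are nonabelian, and any two of them intersect nontrivially.
\item An automorphism of $F$ that fixes a finite-index subgroup of a nontrivial normal subgroup pointwise is the identity.
\item Let $V,W\subseteq F$ be nontrivial and finitely generated. Then $V$ has finite index in its normalizer. The groups $V\cap gWg^{-1}$, for $g\in F$, are finitely generated and fall into finitely many conjugacy classes.
\end{enumerate}

Given a normal subgroup $\Gamma$ of $\Aut(F)$, we let $R_\Gamma:=\{g\in F\mid\ad_g\in\Gamma\}$. This is a characteristic subgroup of $F$. By the above commutator formula, $\Gamma$ acts trivially on $F/R_\Gamma$.

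\subsection{Fixed subgroups and fixed conjugacy classes}

We denote by $\ia$ the kernel of the action of $\Out(F_N)$ on $H_1(F_N;\mathbb{Z}/3\mathbb{Z})$. It has finite index and is torsion-free.

\begin{theorem}[Bestvina--Handel \cite{BH}]\label{thm:bh}
The fixed subgroup of an automorphism of $F_N$ is finitely generated. As $\phi$ ranges over the representatives of a given outer automorphism, the nonabelian groups $\Fix(\phi)$ fall into finitely many conjugacy classes.
\end{theorem}

The next lemma combines two known results, in the same way as \cite[Lemma~5.5]{HW}.

\begin{lemma}\label{lem:periodic}
Let $\psi\in\Aut(F_N)$ have outer class in $\ia$. Let $J\subseteq F_N$ be a nonabelian subgroup such that the conjugacy class of each element of $J$ is $\psi$-periodic.
\\ Then there is a unique $h\in F_N$ such that $\psi$ agrees with $\ad_h$ on $J$.
\end{lemma}

\begin{proof}
Conjugacy classes that are periodic under an element of $\ia$ are fixed \cite[Theorem~II.4.1]{HM}. By \cite{BV}, two tuples in a free group are simultaneously conjugate if every word takes conjugate values on them. This gives $h$ on each finitely generated subgroup of $J$. On nonabelian subgroups $h$ is unique, so one element works for all of $J$.
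\end{proof}

\begin{lemma}\label{lem:acyl}
Let $G$ be a torsion-free finite-index subgroup of an infinite normal subgroup of $\Out(F_N)$.
\\ Then two nontrivial normal subgroups of $G$ never commute.
\end{lemma}

\begin{proof}
The group $\Out(F_N)$ is acylindrically hyperbolic \cite{BF,Osi}. This property passes to finite-index subgroups and to infinite normal subgroups. It implies that the center is finite and that the group is not a direct product of two infinite groups \cite[Corollary~1.5 and Section~7]{Osi}. If $G_1,G_2$ were commuting nontrivial normal subgroups of $G$, then $G_1G_2$ would be acylindrically hyperbolic and torsion-free. Its center would be trivial, so it would equal $G_1\times G_2$, a contradiction.
\end{proof}

\subsection{Direct products in $\Out(F_N)$}

A \emph{splitting} is a minimal action of $F_N$ on a simplicial tree, and it is \emph{free} if edge stabilizers are trivial. We write $G_v$ and $G_e$ for the stabilizers in $F_N$ of a vertex $v$ and an edge $e$. The following statement contains everything we need from \cite{HW}. It builds on \cite{GH} and on a theorem of Guirardel and Levitt, whose proof appears in \cite{HW}.

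\begin{theorem}[Horbez--Wade]\label{thm:hw}
Let $N\ge 3$, and let $K_1,K_2\subseteq\ia$ be commuting nonabelian free subgroups. Then one of the following holds.
\begin{enumerate}[(1)]
\item The group $K_1\times K_2$ preserves a free splitting with one orbit of edges, and acts trivially on the quotient graph.
\item After possibly exchanging the indices and replacing $K_2$ by a nonabelian subgroup, $K_1\times K_2$ preserves a nontrivial splitting $S$ and a bipartition $V_0\sqcup V_1$ of its vertices, such that:
\begin{enumerate}[(a)]
\item edge stabilizers are nontrivial, finitely generated and closed under taking roots;
\item the groups $G_x$ with $x\in V_0$ are proper free factors, and intersect pairwise trivially;
\item for $y\in V_1$, the group $G_y$ is nonabelian and fixes no other vertex, and every element of $K_2$ has a representative which is the identity on $G_y$.
\end{enumerate}
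\end{enumerate}
\end{theorem}

\begin{proof}
All references are to \cite{HW}. Let $\calf$ be a maximal proper free factor system invariant under $K_1\times K_2$. If $\calf$ is sporadic, then (1) holds by Lemma~2.6.

Otherwise $K_1\times K_2$ has unbounded orbits in the free factor graph relative to $\calf$ (Proposition~2.5). So one factor, say $K_2$, has a finite orbit in the Gromov boundary (Proposition~4.2). A finite-index subgroup of $K_2$ fixes the homothety class of an arational $(F_N,\calf)$-tree $T$ (Proposition~2.2). Passing to the commutator subgroup and then to a finite-index subgroup, we may assume that $K_2$ fixes $T$ isometrically and preserves all orbits of branch directions.

Let $S$ be the skeleton of the canonical transverse covering of $T$ given by Theorem~5.4. The vertices in $V_0$ are points of $T$, and those in $V_1$ are the subtrees of the covering. The stabilizers of the former belong to $\calf$ (Lemma~5.3), and they intersect pairwise trivially because $T$ has trivial arc stabilizers. This is (b). The stabilizers of the latter are finitely generated, noncyclic, nonperipheral fixed subgroups of $K_2$ (Theorem~5.4). This gives (c), and shows that $S$ is not a point, as $K_2\neq 1$. By Lemma~5.6, edge stabilizers are nontrivial and closed under roots, and $S$ is invariant under the commensurator of $K_2$ in $\Out(F_N,\calf)$, which contains $K_1$. Finally, edge stabilizers are finitely generated by (F4).
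\end{proof}

\section{Groups of twists}\label{sec:twists}

\emph{In this section, we compute the fixed sets of groups of twists. We then show that a free subgroup normalized by enough twists cannot contain one.}

\medskip
Let $F=F_N$ with $N\ge 3$, and let $F=A\ast\langle z\rangle$. For $u\in A$, let $\lambda(u)$ and $\rho(u)$ be the automorphisms that are the identity on $A$ and satisfy
\[\lambda(u)(z)=u^{-1}z,\qquad\rho(u)(z)=zu.\]
We call them \emph{twists}. The maps $\lambda$ and $\rho$ are injective homomorphisms with commuting images, and no nontrivial twist is inner. Replacing $z$ by $z^{-1}$ exchanges $\lambda$ and $\rho$, so each statement about one applies to the other. We will often use the relations
\begin{equation}\label{eq:poison}
\ad_z\,\lambda(u)\,\ad_z^{-1}=\ad_u\,\lambda(u),\qquad\ad_z^{-1}\,\rho(u)\,\ad_z=\ad_u\,\rho(u),
\end{equation}
which also underlie the nonlinearity theorem of Formanek and Procesi \cite{FP}.

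Let $T$ be the Bass--Serre tree of $F=A\ast\langle z\rangle$. Its vertex set is $F/A$, and for each $g\in F$ there is an oriented edge from $gA$ to $gzA$. For a vertex $v=gA$, we let
\[A_v:=gAg^{-1},\qquad\lambda_v(u):=\ad_g\lambda(u)\ad_g^{-1},\qquad\rho_v(u):=\ad_g\rho(u)\ad_g^{-1}.\]
These do not depend on the choice of $g$ in the coset.

\subsection{Fixed points}

\begin{lemma}\label{lem:fix}
Let $P\subseteq A$ be a nonabelian subgroup, and let $v$ be a vertex of $T$.
\begin{enumerate}[(1)]
\item We have $\Fix(\lambda_v(P))=A_v$.
\item Let $s\colon P\to\Aut(F)$ be a map such that $s(u)$ and $\lambda(u)$ have the same outer class for all $u$. If $\Fix(s(P))$ is nonabelian, then $s$ is the restriction of $\lambda_w$ for a unique vertex $w$.
\item The vertices of $T$ fixed by $\lambda_v(P)$ are $v$ and the origins of the edges that end at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
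We may assume that $v=A$. Write elements of $F$ as reduced words in letters $z^{\pm1}$ and syllables in $A$, where trivial syllables are allowed. The twist $\lambda(u)$ multiplies a syllable on the left by $u$ if it follows $z^{-1}$, and on the right by $u^{-1}$ if it precedes $z$. Reduced words remain reduced.

Suppose that the conjugacy class of a cyclically reduced word involving $z$ is fixed by $\lambda(P)$. Then each syllable takes only finitely many values under $\lambda(P)$. This excludes the cyclic subwords $zaz$ and $z^{-1}az^{-1}$. So there is a cyclic subword $z^{-1}az$, with $a\neq 1$. Then $a$ has finitely many conjugates under $P$, which is impossible as $P$ is nonabelian.

Hence every element whose conjugacy class is fixed by $\lambda(P)$ is elliptic in $T$. As edge stabilizers are trivial, a subgroup made of elliptic elements fixes a vertex. This proves (1). It also shows that in (2) we have $\Fix(s(P))\subseteq A_w$ for some $w$. Then $s(u)=\lambda_w(u)$ by (F1), and $w$ is unique by (1).

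For (3), consider a coset $a_0z^{\epsilon_1}a_1\cdots z^{\epsilon_k}A$ in reduced form, with $k\ge 1$. If $\epsilon_1=1$, then $a_0$ is changed by every nontrivial element of $\lambda(P)$. If $\epsilon_1=-1$ and $k\ge 2$, then $a_1$ becomes $ua_1$, or else $a_1\neq 1$ and it becomes $ua_1u^{-1}$. In both cases it is changed for some $u\in P$. The remaining cosets $a_0z^{-1}A$ are fixed.
\end{proof}

Recall that an automorphism $\phi$ with $\phi(A)=A$ satisfies $\phi(z)=az^{\pm1}b$ for some $a,b\in A$. If the exponent is $-1$, then $\phi$ conjugates $\lambda(A)$ to $\rho(A)$, so it commutes with no nontrivial element of $\lambda(A)$ or $\rho(A)$. If the exponent is $1$, then
\begin{equation}\label{eq:conj}
\phi\lambda(u)\phi^{-1}=\lambda(a^{-1}\phi(u)a),\qquad\phi\rho(u)\phi^{-1}=\rho(b\phi(u)b^{-1}).
\end{equation}

\subsection{Twists in normal subgroups}

\begin{definition}
A normal subgroup of $\Aut(F)$ is \emph{twist-bearing} if it contains a nontrivial twist.
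\end{definition}

Let $\Gamma$ be normal in $\Aut(F)$, and set $P_\Gamma(A):=\{u\in A\mid\lambda(u)\in\Gamma\}$. The group $\Aut(F)$ acts transitively on decompositions $F=A\ast\langle z\rangle$. It follows that $P_\Gamma(A)$ does not depend on $z$, and that $P_\Gamma(\phi(A))=\phi(P_\Gamma(A))$ for all $\phi\in\Aut(F)$. In particular $P_\Gamma(A)$ is normal in $A$, so it is nonabelian for all $A$ when $\Gamma$ is twist-bearing. If $u\in P_\Gamma(A)$, then $\Gamma$ also contains $\rho(u)$, and it contains $\ad_u$ by \eqref{eq:poison}.

\begin{lemma}\label{lem:bearing}
A normal subgroup $\Gamma$ of $\Aut(F_N)$ is twist-bearing if and only if it meets $\Aut(F_{N-1})$ nontrivially. In this case, every finite-index subgroup of $\Gamma$ contains a twist-bearing normal subgroup of $\Aut(F_N)$.
\end{lemma}

\begin{proof}
Suppose that $\phi\in\Gamma$ preserves $A$, fixes $z$, and moves some $u\in A$. Then $[\phi,\lambda(u)]=\lambda(\phi(u)u^{-1})$ is a nontrivial twist in $\Gamma$. Conversely, if $u\in P_\Gamma(A)$ is nontrivial, then $\ad_u\lambda(u)\rho(u)$ belongs to $\Gamma$, fixes $z$, and acts on $A$ as conjugation by $u$.

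A subgroup of index $d$ in $\Gamma$ contains the subgroup generated by all $d!$-th powers of elements of $\Gamma$. The latter is normal in $\Aut(F_N)$ and twist-bearing.
\end{proof}

\begin{lemma}\label{lem:free}
Let $\Gamma_0$ be a twist-bearing normal subgroup of $\Aut(F)$, and let $L\subseteq\Aut(F)$ be a free subgroup normalized by $\Gamma_0$.
\begin{enumerate}[(1)]
\item The group $L$ contains no nontrivial twist.
\item If $\phi\in L$ commutes with a nonabelian subgroup of $\lambda(A)$ or of $\rho(A)$, then $\phi=\ad_a$ for some $a\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P:=P_{\Gamma_0}(A)$. Suppose that $\lambda(u)\in L$ with $u\neq 1$. Choose $p\in P$ such that $w:=[u,p]\neq 1$. Both $\lambda(p)$ and $\ad_{z^{-1}pz}$ lie in $\Gamma_0$, so $L$ contains
\[[\lambda(u),\lambda(p)]=\lambda(w)\qquad\text{and}\qquad[\lambda(u),\ad_{z^{-1}pz}]=\ad_{z^{-1}wz}.\]
As $\lambda(w)$ fixes $z^{-1}wz$, these two elements commute. They generate a copy of $\mathbb{Z}^2$, because no nontrivial power of the first is inner. This contradiction proves (1).

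In (2), the automorphism $\phi$ preserves $A$ by Lemma~\ref{lem:fix}(1). It commutes with a nontrivial element of $\lambda(A)$ or $\rho(A)$, so $\phi(z)=azb$ with $a,b\in A$. For $p\in P$, the commutators $[\phi,\lambda(p)]$ and $[\phi,\rho(p)]$ lie in $L$. They are twists by \eqref{eq:conj}, so they are trivial by (1). Thus $\phi(p)=apa^{-1}=b^{-1}pb$ for all $p\in P$. Hence $b=a^{-1}$, and $\phi$ agrees with $\ad_a$ on $A$ by (F3). So $\phi=\ad_a$.
\end{proof}

\section{Commuting free subgroups of $\Aut(F_N)$}\label{sec:products}

\emph{In this section, we lift the analysis of direct products from $\Out(F_N)$ to $\Aut(F_N)$, and use it to find fixed elements in a prescribed characteristic subgroup.}

\begin{proposition}\label{prop:products}
Let $F$ be a free group of finite rank, and let $R\subseteq F$ be a characteristic subgroup. Let $Q_1,Q_2\subseteq\Aut(F)$ be commuting nonabelian free subgroups that act trivially on $F/R$.
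\\ Then some nontrivial element of $R$ is fixed by a nonabelian subgroup of $Q_1$ or of $Q_2$.
\end{proposition}

The proof takes up the rest of the section. We fix a counterexample in which $F$ has the smallest possible rank, and let $H:=Q_1\times Q_2$. Note that $R\neq 1$. We still have a counterexample after replacing $Q_1$ and $Q_2$ by nonabelian subgroups, an operation that we call \emph{shrinking}.

\subsection{First reductions}

\begin{lemma}\label{lem:U}
Let $U:=\Fix(H)$. The following hold.
\begin{enumerate}[(1)]
\item We have $U\cap R=1$, and $\Fix(Q)=U$ for every nonabelian subgroup $Q$ of $Q_1$ or $Q_2$. In particular, shrinking does not change $U$.
\item Both $Q_1$ and $Q_2$ inject into $\Out(F)$, and $F$ has rank at least $3$.
\item If a proper free factor $B$ is invariant under a nonabelian subgroup of $Q_1$ and under a nonabelian subgroup of $Q_2$, then $B\subseteq U$.
\end{enumerate}
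\end{lemma}

\begin{proof}
The equality $U\cap R=1$ holds because we have a counterexample. Suppose that a nonabelian subgroup $Q\subseteq Q_1$ fixes $g$. For $k\in Q_2$, the element $k(g)g^{-1}$ lies in $R$ and is fixed by $Q$, so it is trivial. Thus $Q_2$ fixes $g$. The same argument with the indices exchanged now shows that $Q_1$ fixes $g$. This proves (1).

Suppose that $Q_1\cap\Inn(F)=\ad(D)$ is nontrivial. It is normal in $Q_1$, so $D$ is nonabelian. The group $Q_2$ fixes $D$ pointwise, so $D\subseteq U$. Then $\ad(D)$ fixes $D$ pointwise, a contradiction. The same applies to $Q_2$. So $\Out(F)$ contains $F_2\times F_2$, and $F$ has rank at least $3$ because $\Out(F_2)$ is virtually free. This proves (2).

For (3), shrink so that $H$ preserves $B$. If some $Q_i$ acts on $B$ with nontrivial kernel, this kernel is nonabelian, and $B\subseteq U$ by (1). Otherwise $Q_1$ and $Q_2$ embed in $\Aut(B)$. The subgroup $R\cap B$ is characteristic in $B$, because automorphisms of $B$ extend to $F$. We then have a counterexample of smaller rank, which is impossible.
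\end{proof}

We shrink so that the outer classes of $H$ lie in $\ia$, and apply Theorem~\ref{thm:hw}. In both cases we get a splitting $S$, and the preimage in $\Aut(F)$ of the stabilizer of $S$ acts on $S$. This action satisfies $\phi(gx)=\phi(g)\phi(x)$, and $\ad_g$ acts as $g$. The group $H$ acts without inversions.

We will use two standard facts about actions on trees. If a group commutes with a loxodromic isometry, then its commutator subgroup fixes the axis pointwise. Also, two commuting finitely generated groups without loxodromic elements fix a common vertex. In particular, if neither $Q_1$ nor $Q_2$ contains a loxodromic element, then after shrinking $H$ fixes a vertex.

\subsection{The case of a free splitting}

Assume that we are in the first case of Theorem~\ref{thm:hw}. We first claim that after shrinking, $H$ fixes a vertex.

We may assume that some $q\in Q_1$ is loxodromic. Let $e$ be an oriented edge on its axis. There is a unique $g\in F$ such that $qe=ge$. The group $[Q_2,Q_2]$ fixes both $e$ and $ge$, so it fixes $g$, and $g\in U$. It follows that $q^ne=g^ne$ for all $n$, so $g$ is loxodromic. As $H$ commutes with $\ad_g$, the commutator subgroups of $Q_1$ and $Q_2$ both fix the axis of $g$. This proves the claim.

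Let $A$ be the stabilizer of a vertex fixed by $H$. By Lemma~\ref{lem:U}(3) we have $A\subseteq U$, and therefore $A\cap R=1$.

Suppose that the splitting is nonseparating, and write $F=A\ast\langle z\rangle$. Let $h\in H$. Then $h$ is the identity on $A$, and $h(z)=azb$ with $a,b\in A$. As $h$ is trivial on $F/R$, we have $azbz^{-1}\in R$. Applying the automorphism $z\mapsto cz$, for $c\in A$, gives $aczbz^{-1}c^{-1}\in R$. Together these show that $[a,c]\in R\cap A=1$. As $c$ is arbitrary and $A$ is nonabelian, we get $a=1$. Then $b\in R\cap A=1$. So $H$ is trivial, a contradiction.

Suppose now that the splitting is separating, and write $F=A\ast B$. For $h\in H$ we have $h(B)=\tau(h)B\tau(h)^{-1}$ for a unique $\tau(h)\in A$, and $\tau$ is an antihomomorphism. If $\tau$ has nontrivial kernel on both $Q_1$ and $Q_2$, then $B\subseteq U$ by Lemma~\ref{lem:U}(3), which gives the contradiction $U=F$. So $\tau$ is injective on one of the factors, and $A$ is nonabelian.

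Choose $h$ with $t:=\tau(h)\neq 1$, and let $b$ belong to a basis of $B$. Write $h(b)=tb't^{-1}$ with $b'\in B$, so that $tb't^{-1}\equiv b$ modulo $R$. Choose an automorphism of $A$ sending $t$ to some $t_1\neq t$, and extend it by the identity on $B$. Applying it, we get $t_1b't_1^{-1}\equiv b$. Hence $d:=t_1t^{-1}$ is a nontrivial element of $A$ that commutes with $b$ modulo $R$. Applying the automorphism $b\mapsto ba$, for $a\in A$, shows that $d$ also commutes with $ba$ modulo $R$. So $[d,a]\in R\cap A=1$ for all $a\in A$, a contradiction.

\subsection{The case of a bipartite splitting}

Assume now that we are in the second case of Theorem~\ref{thm:hw}. We shrink so that $H$ acts trivially on the finite graph $S/F$.

Let $y\in V_1$. By (a) and (b), the stabilizers of distinct edges at $y$ are nontrivial and intersect trivially. By (c), each $k\in Q_2$ can be written uniquely as
\[k=\ad_{g_y(k)}\circ s_y(k),\]
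where $s_y(k)$ is the identity on $G_y$. The automorphism $s_y(k)$ fixes $y$ and every edge at $y$. In particular $ky=g_y(k)y$.

\medskip
\noindent\textbf{Claim 1.} \emph{If a nonabelian subgroup $Q\subseteq Q_1$ fixes $y\in V_1$, then $g_y(k)\in U$ for all $k\in Q_2$.}

Indeed, let $q\in Q$. Then $qs_y(k)q^{-1}$ is the identity on $G_y$ and has the same outer class as $k$, so it equals $s_y(k)$. Therefore $q$ commutes with $\ad_{g_y(k)}$, and Lemma~\ref{lem:U}(1) applies.

\medskip
\noindent\textbf{Claim 2.} \emph{If nonabelian subgroups of both $Q_1$ and $Q_2$ fix a vertex $v$, then $G_v\subseteq U$.}

For $v\in V_0$ this is Lemma~\ref{lem:U}(3). For $v\in V_1$, shrink so that $H$ fixes $v$. The elements $g_v(k)$ then lie in $G_v\cap U$. Each $k\in Q_2$ acts on $G_v$ as conjugation by $g_v(k)$, and it fixes every $g_v(k')$. So these elements commute, and $[Q_2,Q_2]$ acts trivially on $G_v$. Hence $G_v\subseteq U$.

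\medskip
\noindent\textbf{Claim 3.} \emph{If $G_v\subseteq U$, then $H$ fixes every edge at $v$.}

The group $H$ fixes $v$, which is the only vertex of its type fixed by $G_v$. Let $e$ be an edge at $v$, and let $h\in H$. As $h$ acts trivially on $S/F$, we have $he=te$ for some $t\in G_v$. Then $tG_et^{-1}=h(G_e)=G_e$. By (a) and (F4), the group $G_e$ is its own normalizer. So $t\in G_e$ and $he=e$.

\medskip
\noindent\textbf{Claim 4.} \emph{Some vertex $v$ satisfies $G_v\subseteq U$.}

Suppose first that $[Q_2,Q_2]$ fixes a line pointwise. This line contains two edges $e,e'$ at some $y\in V_1$. For $k\in[Q_2,Q_2]$, both $k$ and $s_y(k)$ fix $e$ and $e'$. So $g_y(k)\in G_e\cap G_{e'}=1$. Thus $[Q_2,Q_2]$ is the identity on $G_y$, and $G_y\subseteq U$.

Otherwise, neither $Q_1$ nor $U$ contains a loxodromic element. If some $k\in Q_2$ were loxodromic, then $[Q_1,Q_1]$ would fix a vertex $y\in V_1$ on its axis. By Claim~1 we would have $g:=g_y(k)\in U$. Then $k^ny=g^ny$ for all $n$, so $g$ would be loxodromic. Hence $Q_2$ contains no loxodromic element either. After shrinking, $H$ fixes a vertex, and Claim~2 applies.

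\medskip
By Claims~2 and~3, the inclusion $G_v\subseteq U$ passes from a vertex to its neighbors. By Claim~4, it holds at every vertex. So $U$ contains a nontrivial normal subgroup of $F$, contradicting $U\cap R=1$. This completes the proof of Proposition~\ref{prop:products}.\qed

\section{Characterizing inner automorphisms}\label{sec:inner}

\emph{In this section, we prove that an isomorphism between finite-index subgroups of twist-bearing groups sends inner automorphisms to inner automorphisms.}

\medskip
Let $F=F_N$ and $F'=F_M$ with $N,M\ge 3$. Let $\Gamma\subseteq\Aut(F)$ and $\Gamma'\subseteq\Aut(F')$ be twist-bearing normal subgroups, and let $R':=R_{\Gamma'}$. Let $f\colon\Gamma_1\to\Gamma_2$ be an isomorphism between finite-index subgroups of $\Gamma$ and $\Gamma'$.

\begin{proposition}\label{prop:inner}
Assume that the image of $\Gamma_2$ in $\Out(F')$ is contained in $\IA_M(\mathbb{Z}/3\mathbb{Z})$.
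\\ Then $f(\Gamma_1\cap\Inn(F))\subseteq\Inn(F')$.
\end{proposition}

Using Lemma~\ref{lem:bearing}, we fix a twist-bearing normal subgroup $\Gamma_0$ of $\Aut(F)$ contained in $\Gamma_1$, and we write $P(A):=P_{\Gamma_0}(A)$. Let
\[L:=f^{-1}(\Gamma_2\cap\Inn(F')).\]
This is a free normal subgroup of $\Gamma_1$, so Lemma~\ref{lem:free} applies to it. When $\ad_g\in L$, we define $j(g)\in F'$ by $f(\ad_g)=\ad_{j(g)}$. The map $j$ is an injective homomorphism, and it satisfies $j(\gamma(g))=f(\gamma)(j(g))$ for all $\gamma\in\Gamma_1$. For each corank one free factor $A$, we let
\[P^0(A):=\{u\in P(A)\mid\ad_u\in L\},\]
which is a normal subgroup of $P(A)$.

\begin{lemma}\label{lem:some}
For every $A$, the group $P^0(A)$ is nonabelian.
\end{lemma}

\begin{proof}
Write $F=A\ast\langle z\rangle$ and $P=P(A)$. The groups $f(\lambda(P))$ and $f(\rho(P))$ are commuting nonabelian free subgroups of $\Gamma'$, so they act trivially on $F'/R'$. By Proposition~\ref{prop:products}, a nonabelian subgroup of one of them fixes a nontrivial element $y\in R'$. After replacing $y$ by a power, we have $\ad_y\in\Gamma_2$.

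Then $f^{-1}(\ad_y)$ lies in $L$ and commutes with a nonabelian subgroup of $\lambda(A)$ or $\rho(A)$. By Lemma~\ref{lem:free}(2), it equals $\ad_a$ for some nontrivial $a\in A$. If $p\in P$ does not commute with $a$, then $[a,p]$ is a nontrivial element of $P^0(A)$. We conclude by (F2).
\end{proof}

\begin{lemma}\label{lem:many}
For every $A$, the group $P^0(A)$ contains $[P(A),P(A)]$.
\end{lemma}

\begin{proof}
Write $F=A\ast\langle z\rangle$ and $P=P(A)$, and let $J:=j(P^0(A))$. For $x\in P$, let $\psi_x:=f(\ad_x)$. This automorphism preserves $J$ and commutes with $f(\lambda(P))$. The group $f(\lambda(P))$ fixes $J$ pointwise.

We first show that the conjugacy class of each nontrivial $y=j(u)\in J$ is $\psi_x$-periodic. Let
\[\phi:=f(\lambda(u)),\qquad\phi':=\ad_y\,\phi=f(\ad_u\lambda(u)),\]
and let $V$ and $V'$ be their fixed subgroups. By \eqref{eq:poison}, the automorphism $\ad_u\lambda(u)$ is the identity on $zAz^{-1}$. So $V'$ contains $j(P^0(zAz^{-1}))$, which is nonabelian by Lemma~\ref{lem:some}. As $y\in V$, the intersection $V\cap V'$ is the centralizer $C$ of $y$, which is infinite cyclic.

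Since $\psi_x$ commutes with $\phi$, it preserves $V$. For the same reason, $\psi_x^n(V')$ is the fixed subgroup of $\psi_x^n\phi'\psi_x^{-n}$, an automorphism in the outer class of $\phi$. By Theorem~\ref{thm:bh}, the groups $\psi_x^n(V')$ are finitely generated and lie in finitely many conjugacy classes. By (F4), so do the groups
\[\psi_x^n(C)=V\cap\psi_x^n(V').\]
Hence the conjugacy class of $y$ is $\psi_x$-periodic.

By Lemma~\ref{lem:periodic}, there is a unique $h(x)\in F'$ such that $\psi_x$ agrees with $\ad_{h(x)}$ on $J$. Uniqueness has three consequences.
\begin{itemize}
\item As $J$ is invariant under every $\psi_x$, the map $h\colon P\to F'$ is a homomorphism.
\item Applying $\psi_x$ to the equality $\psi_{x'}(y)=h(x')yh(x')^{-1}$, for $y\in J$, gives $h(xx')=\psi_x(h(x'))h(x)$. Thus
\[[h(x),h(x')]=\psi_x(h(x'))\,h(x')^{-1},\]
and this element lies in $R'$ because $\Gamma'$ acts trivially on $F'/R'$.
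\item As $f(\lambda(P))$ commutes with $\psi_x$ and fixes $J$ pointwise, it fixes $h(x)$.
\end{itemize}

Now let $w\in[P,P]$. Then $h(w)\in R'$, so $\ad_{h(w)}^k\in\Gamma_2$ for some $k\ge 1$. Its preimage under $f$ lies in $L$ and commutes with $\lambda(P)$. By Lemma~\ref{lem:free}(2), this preimage is $\ad_a$ for some $a\in A$. The automorphisms $f(\ad_a)$ and $f(\ad_w^k)$ agree on $J$, so $\ad_a$ and $\ad_w^k$ agree on $P^0(A)$. Hence $a=w^k$, and $\psi_w^k$ is inner. As $\IA_M(\mathbb{Z}/3\mathbb{Z})$ is torsion-free, $\psi_w$ is inner.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inner}]
Let $R^*\subseteq F$ be generated by the groups $[P(A),P(A)]$, for all $A$. This is a characteristic subgroup, and $\ad(R^*)\subseteq L$ by Lemma~\ref{lem:many}. Let $W\subseteq\Gamma_0$ be generated by the twists $\lambda(w)$, for all decompositions $F=A\ast\langle z\rangle$ and all $w\in[P(A),P(A)]$. The group $W$ is normal in $\Aut(F)$ and acts trivially on $F/R^*$. Therefore
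\[[W,\Gamma_1\cap\Inn(F)]\subseteq\ad(R^*)\subseteq L.\]
So the images of $f(W)$ and $f(\Gamma_1\cap\Inn(F))$ in $\Out(F')$ commute. Both are normal in the image of $\Gamma_2$. The first one is nontrivial, since $W\not\subseteq L$ by Lemma~\ref{lem:free}(1). By Lemma~\ref{lem:acyl}, the second one is trivial.
\end{proof}

\section{Commensurations that preserve outer classes}\label{sec:outer}

\emph{In this section, we show that a commensuration of a twist-bearing group which is trivial modulo inner automorphisms comes from an element of $F_N$.}

\begin{proposition}\label{prop:outer}
Let $F=F_N$ with $N\ge 3$, and let $\Delta$ be a finite-index subgroup of a twist-bearing normal subgroup of $\Aut(F)$. Let $\theta\colon\Delta\to\Aut(F)$ be an injective homomorphism such that $\theta(\gamma)$ and $\gamma$ have the same outer class for all $\gamma\in\Delta$.
\\ Then there exists $c\in F$ such that $\theta(\gamma)=\ad_c\,\gamma\,\ad_c^{-1}$ for all $\gamma\in\Delta$.
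\end{proposition}

\begin{proof}
Choose a twist-bearing normal subgroup $\Gamma_0$ of $\Aut(F)$ contained in $\Delta$. Fix a decomposition $F=A\ast\langle z\rangle$ with Bass--Serre tree $T$. Let $P:=P_{\Gamma_0}(A)$, and let $P_v:=gPg^{-1}$ for each vertex $v=gA$. In this proof, $\lambda_v$ and $\rho_v$ are restricted to $P$, so that they take values in $\Gamma_0$. When $\ad_r\in\Delta$, we write $\theta(\ad_r)=\ad_{j(r)}$. As before, $j$ is injective and $j(\gamma(r))=\theta(\gamma)(j(r))$.

Let $v$ be a vertex. The group $\theta(\lambda_v(P))$ fixes the nonabelian group $j(P_v)$. By Lemma~\ref{lem:fix}, there is a unique vertex $v'$ such that $\theta\circ\lambda_v=\lambda_{v'}$, and we have $j(P_v)\subseteq A_{v'}$. The automorphisms $\theta(\rho_v(u))$ and $\rho_{v'}(u)$ have the same outer class and both fix $j(P_v)$, so $\theta\circ\rho_v=\rho_{v'}$. The map $v\mapsto v'$ is injective, because $\theta$ is.

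Consider the edge from $v=gA$ to $w=gzA$. By \eqref{eq:poison}, for all $u\in P$ we have
\begin{equation}\label{eq:edge}
\lambda_w(u)=\ad_{gug^{-1}}\,\lambda_v(u),\qquad\rho_v(u)=\ad_{gzuz^{-1}g^{-1}}\,\rho_w(u).
\end{equation}
Applying $\theta$ to the first equality gives $\lambda_{w'}(u)=\ad_{j(gug^{-1})}\lambda_{v'}(u)$. The right-hand side fixes $v'$, as $j(P_v)\subseteq A_{v'}$. So $\lambda_{w'}(P)$ fixes the vertex $v'\neq w'$. By Lemma~\ref{lem:fix}(3), there is $g'\in F$ such that $v'=g'A$ and $w'=g'zA$.

We now compare the image of \eqref{eq:edge} under $\theta$ with the same equalities for the edge from $v'$ to $w'$. We get
\[j(gug^{-1})=g'ug'^{-1},\qquad j(gzuz^{-1}g^{-1})=g'zuz^{-1}g'^{-1}\]
for all $u\in P$. So $j$ is conjugation by the same element $g'g^{-1}$ on $P_v$ and on $P_w$. A conjugator on a nonabelian subgroup is unique, and $T$ is connected. Hence there is a single $c\in F$ such that $j=\ad_c$ on every $P_v$.

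After composing $\theta$ with conjugation by $\ad_c^{-1}$, we may assume that $j$ is the identity on the normal closure $R^*$ of $P$ in $F$. Let $\gamma\in\Delta$. For $r\in R^*\cap\gamma^{-1}(R^*)$, we have $\theta(\gamma)(r)=j(\gamma(r))=\gamma(r)$. This intersection is nonabelian by (F2), so $\theta(\gamma)=\gamma$ by (F1).
\end{proof}

\section{Conclusion}\label{sec:conclusion}

\emph{In this last section, we combine the two previous ones to prove the results stated in the introduction.}

\begin{proof}[Proof of Theorem~2]
Let $F=F_N$ and $F'=F_M$. By Lemma~\ref{lem:bearing}, both $\Gamma$ and $\Gamma'$ are twist-bearing. Restrict $f$ to an isomorphism $\Gamma_1\to\Gamma_2$ between finite-index subgroups that act trivially on homology mod $3$. Proposition~\ref{prop:inner}, applied to $f$ and to $f^{-1}$, shows that
\[f(\Gamma_1\cap\Inn(F))=\Gamma_2\cap\Inn(F').\]

For $g$ in $F$ or $F'$, let $c_g$ denote conjugation by $\ad_g$. Since $\Gamma$ and $\Gamma'$ are normal, this defines an element of $\Comm(\Gamma)$ or $\Comm(\Gamma')$. This element determines $g$, because finite-index subgroups of $R_\Gamma$ and $R_{\Gamma'}$ are nonabelian.

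Let $h\in F'$. The map $\theta:=f^{-1}c_hf$ is defined on a finite-index subgroup of $\Gamma_1$. For $\gamma$ in this subgroup,
\[\theta(\gamma)\gamma^{-1}=f^{-1}\big([\ad_h,f(\gamma)]\big)\]
is inner. By Proposition~\ref{prop:outer}, we have $\theta=c_{\beta(h)}$ for a unique $\beta(h)\in F$. In the same way, for each $g\in F$ there is a unique $\alpha(g)\in F'$ with $fc_gf^{-1}=c_{\alpha(g)}$ in $\Comm(\Gamma')$. By uniqueness, $\alpha$ and $\beta$ are mutually inverse homomorphisms. In particular $N=M$.

If $\ad_r\in\Gamma_1$, then $fc_rf^{-1}$ is conjugation by the inner automorphism $f(\ad_r)$, so $f(\ad_r)=\ad_{\alpha(r)}$. Now let $\gamma$ be any element of the original domain of $f$. The elements $r$ such that $\ad_r$ and $\ad_{\gamma(r)}$ both lie in $\Gamma_1$ form a finite-index subgroup of $R_\Gamma$. For such $r$, applying $f$ to $\gamma\,\ad_r\gamma^{-1}=\ad_{\gamma(r)}$ gives
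\[f(\gamma)(\alpha(r))=\alpha(\gamma(r)).\]
By (F3), we deduce that $f(\gamma)=\alpha\gamma\alpha^{-1}$.

Finally, an automorphism of $F$ that centralizes a finite-index subgroup of $\Gamma$ fixes a finite-index subgroup of $R_\Gamma$ pointwise. It is trivial by (F3), so $\alpha$ is unique.
\end{proof}

Theorem~1 is the case $\Gamma=\Gamma'$ of Theorem~2. Existence of $\alpha$ shows that both natural maps are surjective, and uniqueness shows that they are injective.

If $R$ is a characteristic subgroup of $F_N$ and $u\in R\cap F_{N-1}$ is nontrivial, then $\lambda(u)$ acts trivially on $F_N/R$. So the kernel of $\Aut(F_N)\to\Aut(F_N/R)$ is twist-bearing. Taking $R=\gamma_{k+1}F_N$ proves the Corollary. If $u$ lies in $\gamma_{k+1}F_{N-1}$ but not in $\gamma_{k+2}F_{N-1}$, then $\lambda(u)$ has infinite order in $\IA_N(k)/\IA_N(k+1)$. So distinct terms of the filtration are not commensurable as subgroups of $\Aut(F_N)$. By Theorem~2, they are not abstractly commensurable.

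\end{document}
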